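\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\HH}{{\mathbb H}^2}
\newcommand{\HHH}{{\mathbb H}^3}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Univalent functions and infinite Riemann surfaces]{The Teichm\"uller space need not be the interior of the space of univalent functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
The Bers embedding places the Teichm\"uller space of a Fuchsian group inside the set of invariant Schwarzian derivatives of univalent functions. By theorems of Gehring and Shiga, the Teichm\"uller space is the interior of this set when the group is trivial or has finite coarea. We prove that this fails for general Fuchsian groups. The counterexample is a group of the first kind that uniformizes an infinite Riemann surface with a bounded ideal triangulation. We also prove that Shiga's theorem has no quantitative form that is independent of the topology of the surface.
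\end{abstract}

\maketitle

\section{Introduction}

The Bers embedding realizes the Teichm\"uller space of a compact Riemann surface of genus at least two as a bounded domain of quadratic differentials. This domain can be described without quasiconformal maps: it is the interior of the set of Schwarzian derivatives of univalent functions. In this paper, we show that the description breaks down for infinite Riemann surfaces.

For a Fuchsian group $\Gamma$ acting on the upper half-plane $\HH$, let $Q_b(\Gamma)$ be the Banach space of $\Gamma$-invariant holomorphic quadratic differentials with finite norm $\|\phi\|=\sup y^2|\phi(z)|$. Let $\mathcal S(\Gamma)\subset Q_b(\Gamma)$ consist of the Schwarzian derivatives of univalent maps $\HH\to\hat\C$. The Teichm\"uller space $T(\Gamma)$ is the subset given by the maps that extend to quasiconformal homeomorphisms of $\hat\C$ conjugating $\Gamma$ into $PSL_2(\C)$. It is open in $Q_b(\Gamma)$ (see \cite{Lehto}), and the problem is whether
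\begin{equation}
\label{eq:problem}
T(\Gamma)=\Int\mathcal S(\Gamma).
\end{equation}

Gehring \cite{Gehring77} proved (\ref{eq:problem}) for the trivial group. Zhuravlev \cite{Zhuravlev} showed that, for every $\Gamma$, the space $T(\Gamma)$ is the component of $\Int\mathcal S(\Gamma)$ that contains the origin. Shiga \cite{Shiga} proved (\ref{eq:problem}) for finitely generated groups of the first kind, and Sugawa \cite{Sugawa95} proved it for the groups that uniformize compact bordered surfaces. These results are in the spirit of Sullivan's theorem \cite{Sullivan} that structural stability implies hyperbolicity for finitely generated Kleinian groups. As far as we know, the question whether (\ref{eq:problem}) holds for every Fuchsian group has remained open.

The companion problem of Bers \cite{Bers} asks whether $T(\Gamma)$ is dense in $\mathcal S(\Gamma)$. The answer is positive for surfaces of finite area (see \cite{Bromberg,BCM}). It is negative for the trivial group by Gehring \cite{Gehring78} and Thurston \cite{Thurston}, for groups of the second kind by Sugawa \cite{Sugawa92}, and for some infinitely generated groups of the first kind by Matsuzaki \cite{Matsuzaki}. For recent work on the Bers boundary of infinite surfaces, see Matsuda \cite{Matsuda}. A failure of density does not decide (\ref{eq:problem}), as the trivial group shows. To disprove (\ref{eq:problem}), one needs a whole ball of univalent maps outside $T(\Gamma)$.

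Following \v Sari\'c and Whitney \cite{SW}, we call a locally finite ideal triangulation of a hyperbolic surface {\it bounded} if its edges join punctures, and both the valences at the punctures and the shears on the edges are uniformly bounded. A surface with such a triangulation is quasiconformally equivalent to the quotient of $\HH$ by a subgroup of $PSL_2(\mathbb Z)$ (see \cite[\S 4]{SW}). Our main result is that (\ref{eq:problem}) fails already in this class.

\begin{thm}
\label{thm:main}
There exist a torsion-free Fuchsian group $\Gamma$ of the first kind and an open ball $B\subset Q_b(\Gamma)$ such that every $\phi\in B$ is the Schwarzian derivative of a univalent map of $\HH$, and none of these maps has a quasiconformal extension to $\hat\C$. In particular, $B$ is disjoint from the closure of $T(\Gamma)$ and
$$
T(\Gamma)\neq\Int\mathcal S(\Gamma).
$$
Moreover, the Riemann surface $\HH/\Gamma$ has a bounded ideal triangulation.
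\end{thm}

Gehring's theorem is quantitative: if a ball of radius $\epsilon$ lies in the universal Teichm\"uller space, then the Teichm\"uller distance from its center to the origin is bounded in terms of $\epsilon$. By compactness, the same is true for each fixed surface of finite area. Stopping our construction after $n$ steps, we obtain

\begin{thm}
\label{thm:finite}
There exist constants $\epsilon_0,C>0$ and, for each $n\geq1$, a hyperbolic surface $\HH/\Gamma_n$ of area at most $Cn$ such that $T(\Gamma_n)$ contains a ball of $Q_b(\Gamma_n)$ of radius $\epsilon_0$ all of whose points are at Teichm\"uller distance at least $n-C$ from the origin.
\end{thm}

The scheme of the proof comes from \cite{SW}, where it is shown that a uniformly small complex change of the shears on a bounded ideal triangulation keeps the developing map injective. A geodesic segment of length one may cross arbitrarily many edges, so the deformation along it is an arbitrarily long composition of M\"obius maps. A cancellation around the punctures keeps this composition close to the identity, and injectivity follows from a nested sequence of disks. The nesting argument goes back to Keen and Series \cite{KeenSeries} (see also \cite{Saric14}). Related chain arguments for univalence are due to Martio and Sarvas \cite{MartioSarvas}.

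We apply this scheme to a Kleinian group that is not quasi-Fuchsian. The group preserves a simply connected domain $\Omega$ that is not a quasidisk: there are pairs of points that are arbitrarily far apart in $\Omega$ but are neighbors when seen from $\HHH$. For the trivial group, this is the situation in which a small Schwarzian derivative can destroy univalence. We arrange that no invariant Schwarzian derivative can do so.

The new ingredient is the cancellation. The neighboring points are paired by elements $r_i$ of the group, and $r_{i+1}$ is a fixed word in $r_i$ and in short loops of the surface. The letter $r_i$ occurs $25$ times in this word, so the length of $r_i$ on the surface grows exponentially. We choose the group so that the derivative of the word with respect to $r_i$ vanishes. An error in $r_i$ is then squared when it is passed on to $r_{i+1}$, and the errors do not accumulate.

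\section{The Schwarzian derivative and the geometry of $\HHH$}
\label{sec:prelim}

Let $\HHH=\{(z,\tau):z\in\C,\ \tau>0\}$, let $d$ be its hyperbolic distance, and let $o=(0,1)$. Let $\delta$ be the distance of the left-invariant Riemannian metric on $PSL_2(\C)$ given by the Hilbert--Schmidt norm on $\mathfrak{sl}_2(\C)$. It is also invariant under right multiplication by the stabilizer $PSU(2)$ of $o$. For $x=g(o)$ with $g\in PSL_2(\C)$, we set $\delta_x(A,B)=\delta(Ag,Bg)$. This left-invariant metric compares two M\"obius maps as seen from $x$. Since $\Ad(g)$ has operator norm $e^{d(o,g(o))}$, we have
\begin{equation}
\label{eq:delta}
\delta_{g(x)}(A,B)=\delta_x(Ag,Bg),\qquad \delta_y(A,B)\leq e^{d(x,y)}\delta_x(A,B).
\end{equation}

Let $\Omega\subset\hat\C$ be a simply connected hyperbolic domain, with hyperbolic density $\rho_\Omega$ of curvature $-1$ and distance $d_\Omega$. For a locally univalent meromorphic function $f$ on $\Omega$, we denote by $S_f$ its Schwarzian derivative and we set $\|S_f\|=\sup\rho_\Omega^{-2}|S_f|$. The {\it osculating map} $M_z$ of $f$ at $z$ is the M\"obius map that agrees with $f$ to the second order at $z$ (see \cite{Thurston}). In particular, $M_z(z)=f(z)$. Nehari's theorem states that if $\Omega$ is a round disk and $\|S_f\|\leq1/2$, then $f$ is univalent. For this and the other classical facts on univalent functions, see \cite{Lehto}.

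Given $z\in\Omega$, let $h$ be a Riemann map from the unit disk onto $\Omega$ with $h(0)=z$, and let $m_z$ be the osculating map of $h$ at $0$. Following Epstein \cite{Epstein}, we define
$$
E(z)=E_\Omega(z)=m_z(o)\in\HHH .
$$
This point does not depend on the choice of $h$, and $E_{g(\Omega)}(g(z))=g(E_\Omega(z))$ for every conformal or anticonformal automorphism $g$ of $\hat\C$. Let $\mathcal C\subset\HHH$ be the convex hull of $\partial\Omega$.

\begin{lem}
\label{lem:epstein}
There is a universal constant $C_0$ with the following properties.
\begin{enumerate}
\item[(i)] If $\infty\notin\Omega$, then $E(z)$ is within $C_0$ of the point $(z,\dist(z,\partial\Omega))$.
\item[(ii)] We have $d(E(z),E(w))\leq3d_\Omega(z,w)+2C_0$ and $d(E(z),\mathcal C)\leq C_0+1$.
\item[(iii)] The round disk $D_z=m_z(\{|u|<1/2\})$ is contained in $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\infty\notin\Omega$, write $h(u)=z+c(u+au^2+\cdots)$, so that $m_z(u)=z+cu/(1-au)$. The theorems of Bieberbach and Koebe give $|a|\leq2$ and $|c|/4\leq\dist(z,\partial\Omega)\leq|c|$. This proves (i).

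For (ii), we may assume that $\infty\in\partial\Omega$. Since $\rho_\Omega(z)\geq1/(2\dist(z,\partial\Omega))$, the map $z\mapsto(z,\dist(z,\partial\Omega))$ is $3$-Lipschitz for the hyperbolic metrics. Its value at $z$ is within distance $1$ of the geodesic from $\infty$ to a point of $\partial\Omega$ nearest to $z$. Thus (ii) follows from (i).

For (iii), let $F=m_z^{-1}\circ h$. Then $1/F(1/u)=u+O(1/u)$ is univalent in $|u|>1$, and the values omitted by such a function have modulus at most $2$.
\end{proof}

\begin{lem}
\label{lem:osculating}
If $d_\Omega(z,w)\leq L$, then $\delta_{E(z)}(M_z,M_w)\leq Le^{3L+2C_0}\|S_f\|$.
\end{lem}

\begin{proof}
We may assume that $\infty\notin\Omega$. The expansion
$$
M_z^{-1}\circ f(\zeta)=\zeta+\tfrac16S_f(z)(\zeta-z)^3+\cdots
$$
shows that $M_z^{-1}\frac{d}{dz}M_z$ is the vector field $\frac12S_f(z)(\zeta-z)^2\partial_\zeta$. Its pullback by $m_z$ is $\frac12S_f(z)\,c\,u^2\partial_u$, where $|c|=2/\rho_\Omega(z)$, and $u^2\partial_u$ has norm $1$. Therefore, when $z$ moves with unit hyperbolic speed, $M_z$ moves with speed at most $\|S_f\|$ for the metric $\delta_{E(z)}$. We integrate along the geodesic from $z$ to $w$ and use (\ref{eq:delta}) and Lemma \ref{lem:epstein}(ii).
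\end{proof}

\section{A Schottky group with a cancellation property}
\label{sec:schottky}

Throughout the paper, $k=25$.

\begin{lem}
\label{lem:schottky}
There is a Schottky group $J$ with a free basis $r,t,p_1,\ldots,p_{k-1}$ such that $t$ fixes $0$ and $\infty$, and
\begin{equation}
\label{eq:sum-ad}
I+\Ad(p_1)+\cdots+\Ad(p_{k-1})=0
\end{equation}
as an endomorphism of $\mathfrak{sl}_2(\C)$.
\end{lem}

\begin{proof}
Let $\mathcal A<PSU(2)$ be the rotation group of a regular tetrahedron. It has order $12$ and acts irreducibly on $\mathfrak{sl}_2(\C)$. If $p$ is loxodromic with multiplier $\kappa$, then $\Ad(p)$ has trace $\kappa+1+\kappa^{-1}$. By Schur's lemma,
$$
\sum_{g\in\mathcal A}\Ad(gpg^{-1})=4(\kappa+1+\kappa^{-1})I .
$$
Choose four points whose $\mathcal A$-orbits consist of $48$ distinct points other than $0$ and $\infty$. Let $p$ fix the first two with multiplier $\kappa>1$, and let $q$ fix the other two with the multiplier $\kappa'<-1$ determined by
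$$
\kappa+\kappa^{-1}+\kappa'+(\kappa')^{-1}=-9/4 .
$$
Let $p_1,\ldots,p_{24}$ be the conjugates of $p$ and $q$ by the elements of $\mathcal A$. Then (\ref{eq:sum-ad}) holds. Let $t(z)=\kappa z$, and let $r$ have multiplier $\kappa$ and two further fixed points.

The $52$ fixed points are distinct and independent of $\kappa$, and $|\kappa'|\to\infty$ as $\kappa\to\infty$. Hence, for large $\kappa$, the $26$ maps pair the boundaries of disjoint small round disks around their fixed points, and they freely generate a Schottky group.
\end{proof}

We fix this group $J$. Let $\Lambda$ be its limit set, let $O=\hat\C\setminus\Lambda$, and let $\Sigma=O/J$. The group $J$ acts freely, properly discontinuously and cocompactly on $\HHH\cup O$, and the quotient is a handlebody with boundary $\Sigma$.

Set $p_0=1$ and $a_j=r^{-1}p_{j-1}^{-1}p_j$ for $1\leq j<k$. Then $p_j=ra_1\cdots ra_j$, so that $r,t,a_1,\ldots,a_{k-1}$ is also a free basis of $J$. By the {\it Cayley tree} and the {\it word distance} we always mean those of this basis. We define one more element $a_k$ by the relation
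\begin{equation}
\label{eq:relation}
trt^{-1}=ra_1\,ra_2\cdots ra_k .
\end{equation}

The left side of (\ref{eq:sum-ad}) is the Fox derivative \cite{Fox} of the word $ra_1\cdots ra_k$ with respect to the letter $r$, evaluated in the adjoint representation. Its vanishing gives the following estimate.

\begin{lem}
\label{lem:cancellation}
There is a constant $C$ with the following property. Let $R,T,A_1,\ldots,A_k\in PSL_2(\C)$ satisfy $\delta(R,r)\leq1$, $\delta(T,t)\leq\eta$ and $\delta(A_j,a_j)\leq\eta$, where $\eta\leq1$. Then
$$
\delta(T^{-1}RA_1RA_2\cdots RA_kT,\,r)\leq C\big(\eta+\delta(R,r)^2\big).
$$
\end{lem}

\begin{proof}
Replacing $T$ by $t$ and each $A_j$ by $a_j$ changes the product by $O(\eta)$. For $R=e^\xi r$ with $\xi\in\mathfrak{sl}_2(\C)$, the relation (\ref{eq:relation}) gives
$$
Ra_1Ra_2\cdots Ra_k=e^{\xi}e^{\Ad(p_1)\xi}\cdots e^{\Ad(p_{k-1})\xi}\,trt^{-1}.
$$
By (\ref{eq:sum-ad}), the smooth map $R\mapsto t^{-1}Ra_1\cdots Ra_kt$ fixes $r$ and has zero derivative at $r$. The estimate follows from Taylor's theorem.
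\end{proof}

We also need the $k+2$ elements in (\ref{eq:relation}) to be represented by disjoint loops on $\Sigma$.

\begin{lem}
\label{lem:rose}
There are a point $z_0\in O$ and $k+2$ simple loops on $\Sigma$, based at the projection of $z_0$ and otherwise disjoint, whose lifts starting at $z_0$ end at $r(z_0),t(z_0),a_1(z_0),\ldots,a_k(z_0)$.
\end{lem}

\begin{proof}
Attach two bands to a closed Euclidean disk $\Delta$ to obtain a torus with one hole $Y_0$. Let $I_0$ be one of the four arcs of $\partial\Delta\cap\partial Y_0$. Since $\Delta$ is simply connected, a path with both ends in $\Delta$ defines an element of the fundamental group. We orient the two bands and name them $t$ and $r$ so that the loop that starts in $I_0$ and runs once around $\partial Y_0$ is $tr^{-1}t^{-1}r$.

Let $\alpha_1$ be a properly embedded arc parallel to $\partial Y_0$, with both ends in the interior of $I_0$, that represents this element. It cuts off a disk, and the rest of $Y_0$ is a torus with one hole that meets $\partial Y_0$ in a subarc of $I_0$. In this torus we choose parallel arcs $\alpha_2,\ldots,\alpha_k$ with ends in that subarc, each representing $r$. The arcs $\alpha_1,\ldots,\alpha_k$ are pairwise disjoint.

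For $1\leq j<k$, we attach a thin band named $a_j$ from the end of $\alpha_j$ to the beginning of $\alpha_{j+1}$, keeping the surface orientable. The fundamental group of the resulting surface $Y$ is free on $r,t,a_1,\ldots,a_{k-1}$. The arcs $\alpha_j$ and the cores of the new bands form a properly embedded arc $\alpha\subset Y$ that represents
$$
tr^{-1}t^{-1}\,ra_1\,ra_2\cdots ra_{k-1}\,r=a_k^{-1}.
$$

Consider the handlebody $Y\times[0,1]$. On $Y\times\{1\}$, we join the core of each band to the center of $\Delta$ by two radii. This gives loops for the $k+1$ basis elements. We join the ends of $\alpha\times\{0\}$ to the same point by vertical segments in $\partial Y\times[0,1]$ followed by radii in $\Delta\times\{1\}$. This gives a loop for $a_k$. All these loops lie on the boundary of the handlebody, and they meet only at the base point.

Every isomorphism between the fundamental groups of two handlebodies is induced by a diffeomorphism (see \cite{McMillan}). We use such a diffeomorphism to carry the loops to $\Sigma$. The ambiguity of a conjugation is removed by the choice of $z_0$.
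\end{proof}

\section{A class of invariant domains with bounded ideal triangulations}
\label{sec:domains}

Fix $n\in\{1,2,\ldots\}\cup\{\infty\}$. The case $n=\infty$ will give Theorem \ref{thm:main}, and finite $n$ will give Theorem \ref{thm:finite}. We suppress $n$ from the notation. All constants and bounds below are independent of $n$, and the index $i$ is always a finite integer.

\subsection{An invariant tree}

The {\it level} of an element of $J$ is the sum of the exponents of $t$ in it. The kernel of the level homomorphism is freely generated by the elements
$$
r_i=t^irt^{-i},\qquad a_{i,j}=t^ia_jt^{-i}
$$
with $i\in\mathbb Z$ and $j<k$. Defining $a_{i,k}$ by the same formula, we get from (\ref{eq:relation}) that
\begin{equation}
\label{eq:recursion}
r_{i+1}=r_ia_{i,1}\,r_ia_{i,2}\cdots r_ia_{i,k}.
\end{equation}

Let $G$ be the group generated by $r_i$ for $0\leq i\leq n$, and by $a_{i,j}$ for $0\leq i<n$ and $j<k$. By (\ref{eq:recursion}), it is also generated by
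\begin{equation}
\label{eq:basis}
r_0\quad\text{and}\quad a_{i,j}\qquad(0\leq i<n,\ 1\leq j\leq k).
\end{equation}
For finite $n$, these are $nk+1$ generators of a free group of rank $nk+1$, so they form a free basis. Taking the union, the same holds for $n=\infty$.

Let $V=\{gt^i:g\in G,\ 0\leq i\leq n\}$. The orbits of $G$ in $V$ are the level sets, and $Vr=V$ because $t^ir=r_it^i$. The preimage in $O$ of the loops of Lemma \ref{lem:rose} is an embedded graph with vertices $v(z_0)$ for $v\in J$, and with edges $[v,vs]$ for $s\in\{r,t,a_1,\ldots,a_k\}$. Let $\Theta$ be the union of the edges $[v,vs]$ with $v\in V$ such that
\begin{itemize}
\item $s\in\{t,a_1,\ldots,a_k\}$ and the level of $v$ is less than $n$, or
\item $s=r$ and the level of $v$ is $0$.
\end{itemize}
The graph $\Theta/G$ is a path with one vertex for each level, together with $k$ loops at each level $i<n$ and one more loop at level $0$. These loops correspond to the free basis (\ref{eq:basis}). Therefore $\Theta$ is a tree with vertex set $V(z_0)$.

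The first generating set of $G$ shows that $V$ also spans a connected subtree of the Cayley tree. Each edge of this subtree either is an edge of $\Theta$ or has the form $[v,vr]$. The edges $[v,vr]$ of positive level do not belong to $\Theta$, and they give the pairs of neighboring points described in the introduction.

\subsection{The chains of disks and the domain $\Omega$}

We thicken the loops of Lemma \ref{lem:rose} to a closed disk with $k+2$ bands in $\Sigma$. Let $U\subset O$ be the corresponding thickening of $\Theta$. It is a simply connected $G$-invariant surface with boundary.

The boundary of the disk and the long sides of the bands form a finite trivalent graph $\mathcal K\subset\Sigma$, and $\partial U$ is a union of lifts of edges of $\mathcal K$. After a small isotopy, we can cover $\mathcal K$ by finitely many small closed disks, round in the charts from $O$, with the following properties. Each disk meets $\mathcal K$ in an arc or a tripod. Each edge of $\mathcal K$ runs through a chain of disks and passes from one to the next at a point of tangency. The disks are otherwise disjoint.

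To obtain the disks, subdivide the edges so that each piece lies in a chart, and place small disks at all vertices and subdivision points. Make the remaining arcs polygonal in their charts and orthogonal to these disks. Then place small disks centered at the corners, and cover the remaining segments by small disks whose diameters are consecutive subsegments.

Let $\mathcal D$ be the family of lifted disks that meet $\partial U$. We take the disks so small that those in $\mathcal D$ miss $\Theta$. Each $D\in\mathcal D$ is tangent to exactly two other members of $\mathcal D$, and from now on a {\it tangency point} means a common point of two members of $\mathcal D$. The two tangency points on $\partial D$ divide it into two open arcs. Exactly one of them lies in $U$, and we call it a {\it side}. Let $P$ be the union of $U\setminus\bigcup_{D\in\mathcal D}D$ and all the sides. It is a simply connected $G$-invariant surface whose boundary components are the sides.

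Since $U$ and $\mathcal D$ are assembled from lifts of finitely many compact subsets of $\Sigma$, they have the following finiteness property.
\begin{itemize}
\item[($*$)] On each compact subset of $O$, the pairs $(g(U),g(\mathcal D))$ have only finitely many different traces, as $g\in J$ and $n$ vary.
\end{itemize}

Let $\sigma_D$ be the reflection in $\partial D$, and let $W$ be the group generated by all $\sigma_D$ with $D\in\mathcal D$. It is normalized by $G$. We define
$$
\Omega=\bigcup_{u\in W}u(P),
$$
and we let $G^+$ be the group of orientation-preserving elements of $WG$.

A non-empty reduced word $u=\sigma_{D_1}\cdots\sigma_{D_m}$ maps $P$ into $D_1$. Hence the tiles $u(P)$ have disjoint interiors, and they are glued along their sides in the pattern of a tree. Each point of a side has a neighborhood in the union of the two adjacent tiles. It follows that $\Omega$ is a simply connected domain invariant under $WG$, and
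\begin{equation}
\label{eq:inclusion}
\Omega\subset U\cup\bigcup_{D\in\mathcal D}D\subset O .
\end{equation}
The stabilizer of $P$ in $WG$ is $G$, which acts freely and properly discontinuously on $O$. An element that exchanges two adjacent tiles reverses orientation. Therefore $G^+$ acts freely and properly discontinuously on $\Omega$, and the Riemann surface
$$
X=\Omega/G^+
$$
is the double of $P/G$ along its sides.

\subsection{The punctures and the triangulation}

Let $p$ be the tangency point of $D,D'\in\mathcal D$. We choose a M\"obius coordinate $\zeta_p$ in which $p=\infty$, the two disks are $\{\Im\zeta_p\leq0\}$ and $\{\Im\zeta_p\geq1\}$, and their sides approach $p$ along $\Re\zeta_p\to+\infty$. There are finitely many $J$-orbits of ordered pairs of tangent lifted disks, and we choose these coordinates $J$-equivariantly.

We fix a large constant $b$ such that, for each $p$, all other disks of $\mathcal D$ and the tree $\Theta$ lie in $\{|\Re\zeta_p|<b\}$. Then the {\it horn} $\{0\leq\Im\zeta_p\leq1,\ \Re\zeta_p>b\}$ lies in $P$, and $P$ misses $\{\Re\zeta_p<-b\}$. We also take $b$ so large that the horns have disjoint closures.

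The reflections $\sigma_D$ and $\sigma_{D'}$ preserve $\Re\zeta_p$. If $u\in W$ is not in the group that they generate, then $u(P)$ lies in the image of a third disk under an element of that group. It follows that
\begin{equation}
\label{eq:cusp}
\{\Re\zeta_p>b\}\subset\Omega\subset\{\Re\zeta_p\geq-b\},
\end{equation}
and in particular $p\notin\Omega$.

In each band of $\Sigma$ we choose a smooth arc that joins a point of tangency on one long side to a point of tangency on the other, and is otherwise disjoint from the disks. We take the arcs to be horizontal in the horns. Their lifts cut $P$ into ideal polygons $P_v$ for $v\in V$, with $v(z_0)\in P_v$ and with vertices at tangency points. The polygon $v^{-1}(P_v)$ has one of three shapes, according to whether the level of $v$ is $0$, $n$, or in between.

For $\beta\geq b$, let $P(\beta)$ be $P$ with the part $\{\Re\zeta_p>\beta\}$ of each horn removed. Let $\rho_O$ be the hyperbolic metric of $O$, which is the lift of the hyperbolic metric of $\Sigma$.

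\begin{lem}
\label{lem:thick}
We have $\rho_O\leq\rho_\Omega$ on $\Omega$. For each $\beta\geq b$ there is a constant $C(\beta)$ such that $\rho_\Omega\leq C(\beta)\rho_O$ on $P(\beta)$, and every point of $P(\beta)$ is joined to $V(z_0)$ by a path in $P(\beta)$ of $\rho_O$-length at most $C(\beta)$.
\end{lem}

\begin{proof}
The first inequality follows from (\ref{eq:inclusion}). The set $P(\beta)$ is closed in $O$, and each of its points has a neighborhood contained in $P$ or in some $P\cup\sigma_D(P)$. By ($*$) and the compactness of $\Sigma$, this neighborhood can be taken to be a $\rho_O$-disk of a fixed radius. The Schwarz lemma gives the second inequality. The last statement holds because the truncated polygons $v^{-1}(P_v\cap P(\beta))$ are compact, connected, piecewise smooth, and of finitely many shapes.
\end{proof}

\begin{prop}
\label{prop:triangulation}
The surface $X$ has a bounded ideal triangulation, and its Fuchsian covering group is of the first kind. If $n$ is finite, the area of $X$ is at most $Cn$.
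\end{prop}

\begin{proof}
We triangulate each of the three shapes by smooth diagonals that are horizontal near their ends. Transporting by $V$ and $W$, we obtain a $G^+$-invariant topological ideal triangulation of $\Omega$. Each tangency point is a vertex of at most two polygons $P_v$, so the valences in the quotient are bounded. For finite $n$, the quotient has $O(n)$ triangles.

Identify $\Omega$ with $\HH$ by a Riemann map. In the coordinate $\zeta_p$, the element $\sigma_D\sigma_{D'}$ is a vertical translation by $2$. By (\ref{eq:cusp}), it moves a point with $\Re\zeta_p>b$ by a $d_\Omega$-distance of at most $2/(\Re\zeta_p-b)$. Hence it acts on $\HH$ as a parabolic element, the horn converges to its fixed point, and $p$ corresponds to a puncture of $X$. Distinct vertices of the triangulation give non-commuting parabolic elements, and so distinct points of $\partial\HH$. We can therefore straighten the edges to disjoint geodesics.

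Consider the horoballs that cover the cusp neighborhoods of $X$ with boundary length $1$. They are pairwise disjoint, and the one at $p$ contains $\{\Re\zeta_p\geq b+4\}$. By Lemma \ref{lem:thick} with $\beta=b+4$, the distance between the horoballs at the two ends of an edge is bounded. The shear on an edge is one half of the alternating sum of these distances over the four sides of the adjacent quadrilateral. Thus the shears are bounded.

Each geodesic edge stays within a bounded distance of the union of its two horoballs. Only finitely many horoballs come that close to a given compact set. The edges that end at one horoball form finitely many orbits of its parabolic stabilizer, so only finitely many of them meet the compact set. Hence the geodesic triangles form a locally finite family. Their union is open and closed, so it equals $\HH$. Since all vertices are parabolic fixed points, the group is of the first kind. The area bound follows by counting the triangles.
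\end{proof}

\section{The convex hull of the boundary of the domain}
\label{sec:hull}

In this section, we show that $E(\Omega)$ is coarsely convex, and we describe the pairs of points of $\Omega$ whose images under $E$ are close.

For $v\in V$, the domain $v^{-1}(\Omega)$ contains a fixed disk around $z_0$, and it omits $0$ and $\infty$ by (\ref{eq:inclusion}). By Lemma \ref{lem:epstein}(i), the point $E_{v^{-1}(\Omega)}(z_0)$ is at a bounded distance from $o$. Therefore
\begin{equation}
\label{eq:orbit}
d\big(E(uv(z_0)),uv(o)\big)\leq C\qquad(u\in W,\ v\in V).
\end{equation}

Let $H_D\subset\HHH$ be the open half-space over $D\in\mathcal D$, and let $\Pi$ be the complement of all $H_D$. The orbit $J(o)$ lies in the convex hull of $\Lambda$, and the disks are compact subsets of $O$ from finitely many $J$-orbits. Hence there is $c_0>0$ such that the balls of radius $c_0$ around the points of $J(o)$ lie in $\Pi$. A non-empty reduced word $\sigma_{D_1}\cdots\sigma_{D_m}$ maps $\Pi$ into the closure of $H_{D_1}$. If $x$ and $y$ lie on opposite sides of $\partial H_D$, at distances $d_1$ and $d_2$ from it, then
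\begin{equation}
\label{eq:reflection}
\cosh d(x,\sigma_D(y))=\cosh d(x,y)-2\sinh d_1\sinh d_2 .
\end{equation}
The points of $W(o)$ are $2c_0$-separated, so every $W$-orbit has a point nearest to $o$. By (\ref{eq:reflection}), that point lies in $\Pi$.

\begin{prop}
\label{prop:hull}
Every point of $\mathcal C$ is within a bounded distance of $E(\Omega)$.
\end{prop}

\begin{proof}
Suppose that $x_m\in\mathcal C$ and $d(x_m,E(\Omega))\to\infty$, where $n$ may depend on $m$. Since $\mathcal C$ and $E(\Omega)$ are $W$-invariant, we may assume that $x_m\in\Pi$. We pass to subsequences whenever needed. Choose $g_m\in J$ such that $g_m(x_m)$ converges to a point $x\in\HHH\cup O$.

Suppose first that the word distance from $1$ to $g_mV$ tends to infinity. Since $g_mV$ spans a connected subtree of the Cayley tree, all its elements share a prefix whose length tends to infinity. By (\ref{eq:inclusion}), $\Omega$ is covered by the $V$-translates of a fixed compact subset of $O$. Hence the domains $g_m(\Omega)$ shrink to a single point of $\Lambda$, and so do the hulls $g_m(\mathcal C)$. This contradicts $x\notin\Lambda$. We may thus assume that the word distance from $1$ to $g_mV$ is bounded.

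If $x\in\HHH$, then $x_m$ is at a bounded distance from $V(o)$, which contradicts (\ref{eq:orbit}). Hence $x\in O$. By ($*$), we may assume that $g_m(U)$ and $g_m(\mathcal D)$ do not depend on $m$ in a neighborhood of $x$. Since $x_m\in\Pi$, the point $x$ is not in the interior of a disk of $g_m(\mathcal D)$.

Suppose that $x$ is not a tangency point of $g_m(\mathcal D)$. If it lies outside all these disks, then by (\ref{eq:inclusion}) a fixed small neighborhood of $x$ is either contained in $g_m(\Omega)$ or disjoint from it. If it lies on the boundary of one disk, this is true for the half of a small symmetric neighborhood that is outside the disk, and by reflection it is true for the whole neighborhood. In both cases a fixed neighborhood of $x$ misses $g_m(\partial\Omega)$. This is impossible, because $x$ is a limit of points of $g_m(\mathcal C)$.

Therefore $p=g_m^{-1}(x)$ is a tangency point of $\mathcal D$, and the coordinate $\zeta_p\circ g_m^{-1}$ does not depend on $m$. Write $x_m=(\xi_m,\tau_m)$ in the coordinate $\zeta_p$. We have $|\Re\xi_m|\leq b$ by (\ref{eq:cusp}), and $0\leq\Im\xi_m\leq1$ because $x_m\in\Pi$. Since $(\xi_m,\tau_m)\to\infty$, we get $\tau_m\to\infty$. By (\ref{eq:cusp}), the point $\xi_m+\tau_m$ lies in $\Omega$ for large $m$, at Euclidean distance $\tau_m+O(b)$ from $\partial\Omega$. By Lemma \ref{lem:epstein}(i), its image under $E$ is at a bounded distance from $x_m$. This contradiction finishes the proof.
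\end{proof}

\begin{definition}
A pair of points $\{uv(z_0),uvr(z_0)\}$ with $u\in W$ and $v\in V$ is called a shortcut. A chain is a finite sequence in $\Omega$ in which any two consecutive points either form a shortcut or are at $d_\Omega$-distance at most $1$.
\end{definition}

The group $W$ maps chains to chains. By Lemma \ref{lem:epstein}(ii) and (\ref{eq:orbit}), consecutive points of a chain have images under $E$ that are at a bounded distance. The converse is the following.

\begin{prop}
\label{prop:chain}
For every $L$ there is $N$ such that any $z,w\in\Omega$ with $d(E(z),E(w))\leq L$ are joined by a chain of at most $N$ steps.
\end{prop}

\begin{proof}
In this proof, bounded means bounded in terms of $L$. Set $L'=L+2C_0$ and $\beta=b+4be^{L'}$.

Suppose first that a $W$-translate of one of the two points, say $z$, lies in $P\setminus P(\beta)$. We apply that element of $W$ to both points and use the coordinate $\zeta_p$ of the horn, so that $\Re z>\beta$. Lemma \ref{lem:epstein}(i) gives
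$$
\dist(w,\partial\Omega)\geq e^{-L'}\dist(z,\partial\Omega),\qquad|z-w|\leq e^{L'}\dist(z,\partial\Omega).
$$
By (\ref{eq:cusp}) and the choice of $\beta$, it follows that
$$
\Re w-b\geq\tfrac12e^{-L'}(\Re z-b),\qquad|z-w|\leq2e^{L'}(\Re z-b).
$$
Thus $z$ and $w$ are at a bounded hyperbolic distance in the half-plane $\{\Re\zeta_p>b\}$, and hence in $\Omega$.

In the remaining case, Lemma \ref{lem:thick} shows that both points are at a bounded $d_\Omega$-distance from $WV(z_0)$. By (\ref{eq:orbit}), it is enough to join $v(z_0)$ to $uv'(z_0)$ by a bounded chain whenever $v,v'\in V$, $u\in W$, and $d(v(o),uv'(o))$ is bounded.

If $u=1$, then $v$ and $v'$ are at a bounded word distance. Each edge of the path between them in the Cayley tree either gives a shortcut or is an edge of $\Theta$. The edges of $\Theta$ have bounded $\rho_\Omega$-length by Lemma \ref{lem:thick}, so we obtain a bounded chain.

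In general, write $u=\sigma_{D_1}\cdots\sigma_{D_m}$ as a reduced word. Let $y_l=\sigma_{D_l}\cdots\sigma_{D_m}v'(o)$ and $y_{m+1}=v'(o)$. The plane $\partial H_{D_l}$ separates $v(o)$ from $y_l$ and is at distance at least $c_0$ from both. By (\ref{eq:reflection}),
$$
\cosh d(v(o),y_{l+1})\leq\cosh d(v(o),y_l)-2\sinh^2c_0 .
$$
Hence $m$ is bounded, $d(v(o),v'(o))$ is bounded, and each plane $\partial H_{D_l}$ is at a bounded distance from $v(o)$.

By proper discontinuity, the disks $v^{-1}(D_l)$ then belong to a finite list. The side on $\partial D_l$ contains a point $q$ of $P(b)$. By Lemma \ref{lem:thick}, $q$ is at a bounded distance from some $v''(z_0)$ with $v''\in V$, for both $\rho_O$ and $\rho_\Omega$. Since $v^{-1}(q)$ lies in a fixed compact subset of $O$, the word distance from $v$ to $v''$ is bounded. By the case $u=1$, a bounded chain joins $v(z_0)$ to $q$. As $\sigma_{D_l}$ fixes $q$, this chain and its reflection join $v(z_0)$ to $\sigma_{D_l}v(z_0)$.

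We apply $\sigma_{D_1}\cdots\sigma_{D_{l-1}}$ to the last chain and concatenate over $l$. The result is a bounded chain from $v(z_0)$ to $uv(z_0)$. By the case $u=1$ and $W$-invariance, a bounded chain joins $uv(z_0)$ to $uv'(z_0)$.
\end{proof}

\section{The univalence of small invariant deformations}
\label{sec:univalence}

In this section, $f$ is a locally univalent meromorphic function on $\Omega$ whose Schwarzian derivative is $G^+$-invariant, and $\epsilon=\|S_f\|$. The invariance gives a homomorphism $\chi:G^+\to PSL_2(\C)$ with $f\circ g=\chi(g)\circ f$. Hence the osculating maps of $f$ satisfy $M_{g(z)}=\chi(g)M_zg^{-1}$.

\subsection{The cancellation across the shortcuts}

We will see in \S\ref{sec:proofs} that the two points of a shortcut of level $i$ are at $d_\Omega$-distance at least a constant multiple of $k^i$. Thus Lemma \ref{lem:osculating} gives no uniform estimate for them, and we use Lemma \ref{lem:cancellation} instead.

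\begin{prop}
\label{prop:shortcut}
There are constants $\epsilon_1,C>0$ such that, if $\epsilon\leq\epsilon_1$, then
$$
\delta_{E(z)}(M_z,M_w)\leq C\epsilon
$$
for every shortcut $\{z,w\}$. Moreover, for $0\leq i\leq n$, the element $\chi(r_i)$ is conjugate to an element $R_i$ with $\delta(R_i,r)\leq1$.
\end{prop}

\begin{proof}
For $v\in V$, set $F_v=M_{v(z_0)}v$. Then $F_{gv}=\chi(g)F_v$ for $g\in G$. If $v$ and $vs$ belong to $V$, it follows that $F_v^{-1}F_{vs}$ depends only on $s$ and on the level $i$ of $v$. For $s=r$, $s=t$ and $s=a_j$, we denote this element by $R_i$, $T_i$ and $A_{i,j}$, respectively. The first is defined for $i\leq n$ and the others for $i<n$. Note that $R_i=F_{t^i}^{-1}\chi(r_i)F_{t^i}$.

By left invariance and (\ref{eq:delta}),
\begin{equation}
\label{eq:frames}
\delta(F_v^{-1}F_{vs},s)=\delta_{vs(o)}(M_{vs(z_0)},M_{v(z_0)}).
\end{equation}
The edges of $\Theta$ have bounded $\rho_\Omega$-length. Therefore Lemma \ref{lem:osculating}, (\ref{eq:delta}) and (\ref{eq:orbit}) give
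$$
\delta(R_0,r)\leq C\epsilon,\qquad\delta(T_i,t)\leq C\epsilon,\qquad\delta(A_{i,j},a_j)\leq C\epsilon .
$$

Let $i<n$. Starting at $t^i$, the two sides of (\ref{eq:relation}) spell two paths in $V$ with the same endpoint. Multiplying the elements $F_v^{-1}F_{vs}$ along them, we obtain
$$
T_iR_{i+1}T_i^{-1}=R_iA_{i,1}\,R_iA_{i,2}\cdots R_iA_{i,k}.
$$
Set $\eta_i=\delta(R_i,r)$. By Lemma \ref{lem:cancellation}, there is $C_1\geq1$ such that, for small $\epsilon$,
$$
\eta_0\leq C_1\epsilon,\qquad\eta_{i+1}\leq C_1(\epsilon+\eta_i^2)\quad\text{whenever }\eta_i\leq1 .
$$
If also $4C_1^2\epsilon\leq1$, induction gives $\eta_i\leq2C_1\epsilon\leq1$ for all $i\leq n$. By (\ref{eq:frames}), (\ref{eq:delta}) and (\ref{eq:orbit}), this is the required estimate for the shortcuts $\{v(z_0),vr(z_0)\}$.

Let $u\in W$. Set $\tilde f=f\circ u$ if $u$ preserves orientation, and $\tilde f=\overline{f\circ u}$ otherwise. Since $u$ preserves $\Omega$ and normalizes $G^+$, the function $\tilde f$ satisfies the same assumptions as $f$, with the same $\epsilon$. Its osculating maps satisfy
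$$
\delta_{E(z)}(\tilde M_z,\tilde M_w)=\delta_{E(u(z))}(M_{u(z)},M_{u(w)}).
$$
The estimate for $\tilde f$ thus gives the estimate for $f$ on the shortcuts $\{uv(z_0),uvr(z_0)\}$.
\end{proof}

\begin{prop}
\label{prop:close}
For every $L$ there is a constant $C(L)$ such that, if $\epsilon\leq\epsilon_1$ and $d(E(z),E(w))\leq L$, then $\delta_{E(z)}(M_z,M_w)\leq C(L)\epsilon$.
\end{prop}

\begin{proof}
Join $z$ to $w$ by the chain of Proposition \ref{prop:chain}. The images of its points under $E$ stay at a bounded distance from $E(z)$. We apply Lemma \ref{lem:osculating} or Proposition \ref{prop:shortcut} to each step, move the base point to $E(z)$ by (\ref{eq:delta}), and add the estimates.
\end{proof}

\subsection{The nested disks}

\begin{thm}
\label{thm:univalent}
There is $\epsilon_0\in(0,\epsilon_1]$, independent of $n$, such that $f$ is univalent on $\Omega$ whenever $\|S_f\|<\epsilon_0$.
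\end{thm}

\begin{proof}
We take $\epsilon_0\leq1/2$. Let $z\neq w$ be points of $\Omega$. The hyperbolic metric of a round disk in $\Omega$ is at least $\rho_\Omega$, so Nehari's theorem shows that $f$ is univalent on the disks $D_z$ and $D_w$ of Lemma \ref{lem:epstein}(iii). We may therefore assume that $w\notin D_z$ and $z\notin D_w$.

Change the coordinate by a M\"obius map so that $z=0$ and $w=\infty$. A geodesic from $0$ to a point of modulus at least $1/2$ passes within distance $\sinh^{-1}(2)<2$ of $o$. Applying $m_z$ and $m_w$, we see that $E(z)$ and $E(w)$ are within distance $2$ of points $(0,\tau)$ and $(0,\tau')$ of the geodesic from $z$ to $w$.

The map $\tau^{-1}m_z$ fixes $0$ and moves $o$ by at most $2$. By compactness, $D_z$ contains $\{|\zeta|<c\tau\}$ for a universal constant $c>0$. In the same way, $D_w$ contains $\{|\zeta|>\tau'/c\}$. These two disks do not cover $\hat\C$, so $\tau'\geq c^2\tau$. Hence there is an integer $m\geq1$ such that $|\log(\tau'/\tau)-m|$ is bounded by a universal constant.

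Let $x_l=(0,e^l\tau)$ for $0\leq l\leq m$. The points $x_0$ and $x_m$ are at a bounded distance from $E(z)$ and $E(w)$, and hence from $\mathcal C$. By convexity, all $x_l$ are at a bounded distance from $\mathcal C$. By Proposition \ref{prop:hull}, there are points $w_0=z,w_1,\ldots,w_m=w$ in $\Omega$ such that $d(E(w_l),x_l)$ is bounded. Proposition \ref{prop:close} and (\ref{eq:delta}) give
\begin{equation}
\label{eq:step}
\delta_{x_l}(M_{w_l},M_{w_{l+1}})\leq C\epsilon,
\end{equation}
where $C$ does not depend on $z$, $w$, $l$, $n$ or $f$.

Let $B_l=\{|\zeta|<e^l\tau\}$. There is a universal $\eta>0$ such that every M\"obius map $A$ with $\delta(A,I)\leq\eta$ sends the unit disk into $\{|\zeta|<e\}$. We choose $\epsilon_0$ so that $C\epsilon_0\leq\eta$. After rescaling by $e^l\tau$, the estimate (\ref{eq:step}) shows that $M_{w_{l+1}}^{-1}M_{w_l}(B_l)\subset B_{l+1}$. Therefore
$$
f(z)=M_{w_0}(0)\in M_{w_0}(B_0)\subset M_{w_1}(B_1)\subset\cdots\subset M_{w_m}(B_m).
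$$
The point $f(w)=M_{w_m}(\infty)$ does not belong to the last disk. Thus $f(z)\neq f(w)$.
\end{proof}

\section{The quasiconformal extensions and the Teichm\"uller space}
\label{sec:proofs}

Let $h:\HH\to\Omega$ be a Riemann map and let $\Gamma=h^{-1}G^+h$, so that $X=\HH/\Gamma$. Then $S_h\in Q_b(\Gamma)$. Let $B\subset Q_b(\Gamma)$ be the open ball with center $S_h$ and radius $\epsilon_0$.

The pullback $h^*$ is an isometry from the bounded $G^+$-invariant holomorphic quadratic differentials on $\Omega$ onto $Q_b(\Gamma)$, and $S_{f\circ h}=h^*S_f+S_h$. Thus every point of $B$ has the form $S_{f\circ h}$, where $f$ is as in \S\ref{sec:univalence} and $\|S_f\|<\epsilon_0$. By Theorem \ref{thm:univalent},
\begin{equation}
\label{eq:ball}
B\subset\mathcal S(\Gamma).
\end{equation}

\begin{prop}
\label{prop:dilatation}
There is a constant $c>0$ with the following property. If $S_{f\circ h}\in B$ and $f\circ h$ extends to a $K$-quasiconformal homeomorphism of $\hat\C$, then $K\geq ck^i$ for all $0\leq i\leq n$.
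\end{prop}

\begin{proof}
We first estimate the translation length $\ell_i$ of $\gamma_i=h^{-1}r_ih$. On the band of $r$ in $\Sigma$, choose a smooth function that equals $0$ near the beginning of the band and $1$ near its end. We lift its differential to the bands of $r$ contained in $U$, and extend it by zero. This gives a closed $G$-invariant $1$-form on $U$ that is bounded for the metric $\rho_O$. Its integral from a point $q$ to $g(q)$ is the sum of the exponents of $r_0$ when $g\in G$ is written in the basis (\ref{eq:basis}). By (\ref{eq:recursion}), this sum is $k^i$ for $g=r_i$.

The folding map $\Omega\to P$ that sends $u(q)$ to $q$, for $u\in W$ and $q\in P$, commutes with $G$ and preserves the $\rho_\Omega$-lengths of paths. It takes a path from $z$ to $r_i(z)$ to a path in $P\subset U$ along which the form has integral $k^i$. Since $\rho_\Omega\geq\rho_O$, we conclude that $\ell_i\geq c'k^i$ for a constant $c'>0$. In particular, $\gamma_i$ is hyperbolic.

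Fix $i$ and two distinct points of $\HH$. The spherical distance between their images under $\gamma_i^m$ is $O(e^{-m\ell_i})$ as $m\to\infty$. A $K$-quasiconformal homeomorphism of $\hat\C$ is H\"older continuous with exponent $1/K$. Hence the images of the two points under $f\circ h\circ\gamma_i^m=\chi(r_i)^m\circ f\circ h$ are at spherical distance $O(e^{-m\ell_i/K})$.

On the other hand, Proposition \ref{prop:shortcut} shows that $\chi(r_i)$ is conjugate to a map $R_i$ with $\delta(R_i,r)\leq1$. Such a map is $e^{C}$-bi-Lipschitz for the spherical metric, with $C$ independent of $i$, $n$ and $f$. So the same distance is at least a positive multiple of $e^{-mC}$. Letting $m\to\infty$, we get $\ell_i\leq CK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $n=\infty$. The group $\Gamma$ is torsion-free because $G^+$ acts freely on $\Omega$. By Proposition \ref{prop:triangulation}, it is of the first kind and $X$ has a bounded ideal triangulation. By (\ref{eq:ball}), every point of $B$ is the Schwarzian derivative of a univalent map. Since $i$ is arbitrary in Proposition \ref{prop:dilatation}, none of these maps has a quasiconformal extension. Hence the open set $B$ is disjoint from $T(\Gamma)$, and therefore from its closure.
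\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Take $n$ finite and let $\Gamma_n=\Gamma$. By Proposition \ref{prop:triangulation}, the area of $X$ is at most $Cn$. Shiga's theorem \cite{Shiga} states that $\Int\mathcal S(\Gamma)=T(\Gamma)$ for every finitely generated Fuchsian group of the first kind. Thus (\ref{eq:ball}) gives $B\subset T(\Gamma_n)$. By Proposition \ref{prop:dilatation} with $i=n$, the Teichm\"uller distance from the origin to any point of $B$ is at least $\frac12\log(c\,25^n)\geq n-C$.
\end{proof}

\begin{rem}
By Zhuravlev's theorem, the set $\Int\mathcal S(\Gamma)$ of Theorem \ref{thm:main} is disconnected. We do not know how many components it has. The group $\Gamma$ is quasiconformally conjugate to a subgroup of $PSL_2(\mathbb Z)$, but the identity (\ref{eq:sum-ad}) is not preserved by quasiconformal deformations. Our argument therefore does not decide whether (\ref{eq:problem}) can fail for a subgroup of $PSL_2(\mathbb Z)$ itself, or whether its validity depends only on the quasiconformal class of the surface.
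\end{rem}

\end{document}
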